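\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\def\R{\mathbb R}
\def\H{\mathbb H}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\E{\mathbb E}
\def\area{\mathrm{area}}
\def\vol{\mathrm{vol}}
\def\cA{\mathcal A}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cH{\mathcal H}
\def\cI{\mathcal I}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cQ{\mathcal Q}
\def\cT{\mathcal T}
\def\cZ{\mathcal Z}
\def\bs{\backslash}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title[A sharp bound for the minimal surface entropy]{A sharp bound for the minimal surface entropy by the volume entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Calegari, Marques, and Neves bounded the minimal surface entropy of a metric on a closed hyperbolic $3$-manifold by twice the square of its volume entropy. We show that for equidistributed surfaces the optimal constant is $1/2$ and that, among all Riemannian metrics, only those of constant curvature attain it. The same holds for the full count precisely when the manifold has no closed totally geodesic surface. The underlying area inequality and its rigidity are proved in every dimension.
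\end{abstract}

\maketitle

\section{Introduction}

Every Riemannian metric $h$ on a closed orientable surface $S$ of genus $g\geq 2$ satisfies
\begin{equation}\label{katok}
\area_h(S)\,E_{vol}(h)^2\geq 4\pi(g-1),
\end{equation}
with equality exactly in constant curvature. Here $E_{vol}(h)$ is the volume entropy, the exponential growth rate of balls in the universal cover. This goes back to Katok \cite{katok}, and Besson--Courtois--Gallot \cite{BCG} found the corresponding sharp bound for the volume of a closed hyperbolic manifold of any dimension. In this paper we prove the sharp bound for the areas of nearly geodesic surfaces inside such a manifold, and we apply it to the counting problem of Calegari--Marques--Neves \cite{CMN}.

We first recall that problem. Let $(M,\bar h)$ be a closed orientable hyperbolic $3$-manifold. All closed surfaces below are connected and oriented. Denote by $S_\varepsilon(M)$ the set of conjugacy classes $\Pi$ of surface subgroups of $\pi_1(M)$ whose limit set is a $(1+\varepsilon)$-quasicircle. Given a metric $h$, let $\area_h(\Pi)$ be the infimum of the areas of the $\pi_1$-injective immersions that represent $\Pi$. The \emph{minimal surface entropy} of $h$ is
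\begin{equation}\label{entropy}
E(h)=\lim_{\varepsilon\to0}\liminf_{L\to\infty}\frac{\ln\#\{\Pi\in S_\varepsilon(M):\area_h(\Pi)\leq4\pi(L-1)\}}{L\ln L}.
\end{equation}
The main theorem of \cite{CMN} has two parts. The first is that every metric satisfies
\begin{equation}\label{old}
E(h)\leq 2E_{vol}(h)^2.
\end{equation}
The second is that $E(h)\geq E(\bar h)=2$ when the sectional curvature is at most $-1$, with equality only if $h$ is hyperbolic. Since $E_{vol}(\bar h)=2$, inequality \eqref{old} is off by a factor of four at the hyperbolic metric.

Two more notions enter our statement. An immersed closed surface $S$ defines a probability measure $\nu_S$ on the Grassmann bundle $Gr_2(M)$, by averaging over its tangent planes with respect to hyperbolic area. Let $\bar\nu$ be the Liouville probability measure of $\bar h$ on $Gr_2(M)$. For small $\varepsilon$, each $\Pi\in S_\varepsilon(M)$ has a unique least area representative $S_\Pi$ for $\bar h$. Following Marques--Neves \cite{MN}, we define $E_{\bar\nu}(h)$ by \eqref{entropy}, counting only those $\Pi$ for which $\nu_{S_\Pi}$ is within $\varepsilon$ of $\bar\nu$, in a fixed metric for the weak topology. Next, a subgroup $G<\pi_1(M)$ has a critical exponent $\delta_h(G)$ for its action on the universal cover of $(M,h)$. We set
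$$\delta_F(h)=\sup\{\delta_h(G):G<\pi_1(M)\text{ is a Fuchsian surface group}\},$$
with $\delta_F(h)=0$ if $(M,\bar h)$ has no closed immersed totally geodesic surface.

\begin{thm}\label{main.thm}
Let $(M,\bar h)$ be a closed orientable hyperbolic $3$-manifold.
\begin{itemize}
\item[(i)] Every Riemannian metric $h$ on $M$ satisfies
$$E_{\bar\nu}(h)\leq \tfrac12E_{vol}(h)^2,$$
with equality if and only if $h$ has constant sectional curvature.
\item[(ii)] Every Riemannian metric $h$ on $M$ satisfies
$$E(h)\leq\max\left\{\tfrac12E_{vol}(h)^2,\ 2\delta_F(h)^2\right\}<2E_{vol}(h)^2,$$
and the first inequality is an equality for $h=\bar h$.
\item[(iii)] The inequality $E(h)\leq\frac12E_{vol}(h)^2$ holds for all metrics $h$ if and only if $(M,\bar h)$ has no closed immersed totally geodesic surface. In that case equality holds if and only if $h$ has constant sectional curvature.
\end{itemize}
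\end{thm}

Thus the first part of the theorem in \cite{CMN} becomes a sharp and rigid inequality, still with no hypothesis on the curvature of $h$. We leave the second part unchanged. Manifolds with no closed totally geodesic surface exist \cite[Section 5.3]{MR}.

The theorem comes from an area estimate valid in every dimension. Call a sequence of closed immersed surfaces $S_i$ in a hyperbolic manifold \emph{asymptotically geodesic} if their second fundamental forms satisfy $\sup_{S_i}|A|\to0$, and \emph{equidistributed} if $\nu_{S_i}\to\bar\nu$.

\begin{thm}\label{area.thm}
Let $(M,\bar h)$ be a closed orientable hyperbolic manifold of dimension $n\geq3$. Let $S_i$ be an asymptotically geodesic and equidistributed sequence of closed surfaces, with homotopy classes $\Pi_i$. Then every Riemannian metric $h$ on $M$ satisfies
$$\liminf_{i\to\infty}\frac{\area_h(\Pi_i)}{\area_{\bar h}(S_i)}\geq\frac{(n-1)^2}{E_{vol}(h)^2},$$
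with equality if and only if $h$ has constant sectional curvature.
\end{thm}

Constructions of such sequences can be found in \cite{labourie,LN} for $n=3$ and in \cite{jiang2} for odd $n$.

One consequence concerns Gromov's average area ratio $\mathrm{Area}(h/\bar h)$, which is the $\bar\nu$-average of the quotient of the area elements of $h$ and $\bar h$ \cite{gromov}. For $n=3$, Lowe--Neves \cite[Theorem 1.2]{LN} proved that $\mathrm{Area}(h/\bar h)E_{\bar\nu}(h)\geq2$, with equality only for multiples of $\bar h$. Together with Theorem \ref{main.thm} (i) this gives the following.

\begin{cor}
If $n=3$, then $\mathrm{Area}(h/\bar h)\,E_{vol}(h)^2\geq4$ for every metric $h$, with equality if and only if $h$ is a constant multiple of $\bar h$.
\end{cor}

Inequality \eqref{old} is proved in \cite{CMN} by applying \eqref{katok} to one surface at a time, which detects only the orbit growth along that surface. An equidistributed sequence also produces growth in the $n-2$ transverse directions. To capture it, we uniformize almost minimizing surfaces for $h$, as Katok does, and pass to a $\mathrm{PSL}(2,\R)$-invariant measure on a space of parametrized circles at infinity. A counting argument then finds entropy $1$ along the surfaces and $(n-2)s$ across them, where $s\geq1$ compares two hyperbolic structures. No regularity theory for minimal surfaces in $(M,h)$ is needed.

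In the case of equality, every round circle bounds a hyperbolic plane that is isometrically embedded for $h$. In negative curvature such planes are unique, and this is used to prove rigidity in \cite{CMN,labourie}. For an arbitrary metric we argue differently. We show that the circle is a Lipschitz function of the tangent plane, so these planes fill a set of positive measure in $Gr_2(M)$. A density argument completes the proof.

Several of our tools are borrowed. Laminar measures in this subject are due to Labourie \cite{labourie}, and the comparison of entropy with stretch to Katok \cite{katok} and Knieper \cite{knieper}. Lemma \ref{stretch} adapts Bonahon's proof \cite{bonahon} of Thurston's inequality for random geodesics. Lemma \ref{smear} combines Gromov--Thurston smearing \cite[Chapter 6]{thurston} with the mass transport principle. The exchange of nearby minimizers in Proposition \ref{lipschitz} is in the spirit of Mather's graph theorem \cite{mather}. Lemma \ref{density} is a version of the known argument about hyperbolic sets of positive volume \cite{AP}.

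We end with the earlier results closest to ours. Marques--Neves \cite{MN} proved for negatively curved $h$ in dimension three the sharp inequality $E_{\bar\nu}(h)h_L(h)\vol_h(M)\leq4\vol_{\bar h}(M)$, where $h_L$ is the Liouville entropy. Combined with \cite{BCG}, it gives $E_{\bar\nu}(h)\leq E_{vol}(h)^3/(2h_L(h))$. Theorem \ref{main.thm} removes from this bound both the curvature hypothesis and the factor $E_{vol}/h_L\geq1$. They also found that closed totally geodesic surfaces obstruct their inequality for $E(h)$, and our proof of the ``only if'' in (iii) follows theirs.

Lowe--Neves \cite{LN} showed that $E_{\bar\nu}(h)\leq2$, with rigidity, when the scalar curvature is at least $-6$. Jiang \cite{jiang1} extended the theorem of \cite{CMN} to odd dimensions, with the constant of \eqref{old}. Manifolds with cusps are treated by Jiang--Vargas Pallete \cite{JV}, and $k$-surfaces by Alvarez--Lowe--Smith \cite{ALS}.

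\section{Notation and preliminaries}

We write $M=\Gamma\bs\H^n$, with $n\geq3$ unless stated otherwise. Lengths, areas and distances without a subscript are hyperbolic, and $d_h$ is the distance on $\H^n$ of the lift of $h$. Fix $K\geq1$ with $K^{-2}\bar h\leq h\leq K^2\bar h$, a point $o\in\H^n$, and a bounded Borel fundamental domain $\Delta$ containing $o$. For $G<\Gamma$ we have
$$\delta_h(G)=\limsup_{r\to\infty}\frac1r\ln\#\{\gamma\in G:d_h(o,\gamma o)\leq r\},\qquad \delta_h(\Gamma)=E_{vol}(h).$$

The space $(\H^n,d_h)$ is geodesic and Gromov hyperbolic, with boundary $S^{n-1}_\infty$. By the Morse Lemma there is $C_0=C_0(h)$ such that
\begin{equation}\label{morse}
d_h(x,y)+d_h(y,z)\leq d_h(x,z)+C_0
\end{equation}
whenever $x,y,z$ lie in this order on a $2$-bi-Lipschitz embedding of $\R$ in $\H^n$.

\subsection{Frames}
Let $H=\mathrm{PSL}(2,\R)$ act on the upper half-plane $\H^2$, with boundary $S^1=\R\cup\{\infty\}$ and base point $z_0=\sqrt{-1}$. Set $a_t(z)=e^tz$, and let $\mathrm{SO}(2)$ denote the stabilizer of $z_0$.

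Let $\cF$ be the space of isometric embeddings $\H^2\to\H^n$. We identify such an embedding with its boundary map and with its orthonormal $2$-frame at $z_0$. The group $\Gamma$ acts on the left and $H$ on the right. The Liouville probability measure $\bar\mu$ on $\Gamma\bs\cF$ projects to $\bar\nu$.

We use two consequences of the Howe--Moore theorem \cite{HM}: $\bar\mu$ is $H$-ergodic, and the flow $a_t$ is mixing in every ergodic probability preserving action of $H$. We also use the following case of Ratner's theorem \cite{ratner} (see also \cite[Section 2]{labourie}).

\begin{thm}\label{ratner}
If $n=3$, an ergodic $H$-invariant probability measure on $\Gamma\bs\cF$ is either $\bar\mu$ or is carried by a compact $H$-orbit. Such an orbit consists of the positive frames tangent to a closed immersed totally geodesic surface.
\end{thm}

\subsection{Parametrized circles}
Here we allow $n=2$. Let $\cE$ be the space of continuous injective maps $\theta:S^1\to S^{n-1}_\infty$ with the uniform topology. There is a unique $\hat\theta\in\cF$ that agrees with $\theta$ at $0,1,\infty$. It depends continuously and equivariantly on $\theta$. Set
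$$p(\theta)=\hat\theta(z_0),\qquad P(\theta)=\hat\theta(\H^2).$$
Note that $p(\theta)$ lies on the geodesic from $\theta(0)$ to $\theta(\infty)$. The quotient $X=\Gamma\bs\cE$ is a Polish space. It contains the compact set $\Gamma\bs\cF$, and homeomorphisms of $S^1$ act continuously on it from the right.

We call $\theta$ \emph{round} if its image is a round circle. In that case
$$\theta=\hat\theta\circ N(\theta),$$
where $N(\theta)$ belongs to the group $\cH$ of homeomorphisms of $S^1$ that fix $0,1,\infty$. When $n=2$ every $\theta$ is round, and $\hat\theta\in H$ if $\theta$ preserves orientation.

\subsection{Cross-ratios}
For a positively ordered quadruple $Q=(a,b,c,d)$ in $S^1$, set
$$\cL(Q)=\ln\frac{(c-a)(d-b)}{(c-b)(d-a)}=\int_{[a,b]\times[c,d]}\frac{dx\,dy}{(x-y)^2}.$$
This quantity is $H$-invariant and increases with the two arcs. Every $Q$ is $H$-equivalent to $(\infty,0,1,e^t)$ with $t=\cL(Q)$. With $Q^\perp=(b,c,d,a)$ we have
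\begin{equation}\label{relation}
e^{-\cL(Q)}+e^{-\cL(Q^\perp)}=1.
\end{equation}

\begin{lemm}\label{compact.homeo}
Let $Q_1,Q_2,\dots$ list the positively ordered quadruples in $\Q\cup\{\infty\}$. For any constants $C_j$, the set of $\psi\in\cH$ with $\cL(\psi Q_j)+\cL(\psi^{-1}Q_j)\leq C_j$ for all $j$ is compact.
\end{lemm}
\begin{proof}
By \eqref{relation}, the cross-ratio of $\psi Q_j$ stays in a compact set of nondegenerate values. Since $\psi$ fixes $0,1,\infty$, the image of any other rational point stays away from these three. Using the quadruple formed by $0,\infty,x,y$, we then see that the images of two distinct rationals $x,y$ stay a definite distance apart. The same holds for $\psi^{-1}$. By monotonicity, the lower bounds for $\psi^{-1}$ give equicontinuity of $\psi$, and conversely. Now apply Arzel\`a--Ascoli.
\end{proof}

\subsection{Asymptotically geodesic surfaces}
Let $S_i$ be asymptotically geodesic. We discard finitely many terms when needed. By the Gauss equation the curvature of $S_i$ tends to $-1$ uniformly, so we can uniformize $S_i=F_i\bs\H^2$ with $F_i<H$. Let $f_i:\H^2\to\H^n$ lift the immersion.

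\begin{lemm}\label{geodesic.lemm}
The conformal factor of $f_i$ tends to $1$ uniformly, and $f_i$ is a $(1+o(1))$-bi-Lipschitz embedding. In particular $S_i$ is $\pi_1$-injective and $f_i$ has a boundary map $q_i\in\cE$. Moreover:
\begin{itemize}
\item[(a)] for any $y_i\in H$, the sequence $\Gamma q_iy_i$ subconverges in $X$ to a point of $\Gamma\bs\cF$;
\item[(b)] for each $z\in\H^2$, the distance in $Gr_2(\H^n)$ between the tangent planes of $f_iy$ and $\widehat{q_iy}$ at $z$ tends to zero, uniformly in $y\in H$.
\end{itemize}
\end{lemm}
\begin{proof}
The first assertion follows from the maximum principle. The second holds because an arc in $\H^n$ with geodesic curvature at most $\varepsilon<1$ has endpoints at distance at least $\sqrt{1-\varepsilon^2}$ times its length.

Choose $\gamma_i\in\Gamma$ with $\gamma_if_i(y_iz_0)\in\Delta$. A subsequence of $\gamma_if_iy_i$ converges locally uniformly to an element of $\cF$. The boundary maps converge uniformly by the Morse Lemma. The tangent planes converge because the intrinsic geodesics have curvature tending to zero. This gives (a) and (b).
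\end{proof}

\section{Laminar measures}\label{laminar.section}

A \emph{laminar measure} is an $H$-invariant Borel probability measure $m$ on $X$. It is \emph{round} if almost every $\theta$ is round. For $t\geq0$ set
$$D_t(\theta)=d(p(\theta),p(\theta a_t)),\qquad D^h_t(\theta)=d_h(p(\theta),p(\theta a_t)).$$
Both are subadditive cocycles over the flow $a_t$. On round circles $D_t(\theta)=\ln N(\theta)(e^t)$, and this cocycle is additive. The \emph{stretch} of $m$ and, when the stretch is finite, the \emph{drift} of $m$ are
$$s(m)=\int D_1\,dm,\qquad\lambda_h(m)=\lim_{t\to\infty,\ t\in\N}\frac1t\int D_t^h\,dm.$$

Let $\cT\subset H$ be the set of $k$ for which $kz_0$ lies in the ideal triangle with vertices $0,1,\infty$. Normalize the Haar measure $dk$ so that $\cT$ has measure one. We associate with $m$ the probability measure on $\Gamma\bs\cF$ given by
$$\mu_m(\phi)=\int_X\int_{\cT}\phi(\hat\theta k)\,dk\,dm(\theta).$$

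This section is devoted to the following estimate, which is the source of the sharp constant.

\begin{thm}\label{drift.thm}
Let $m$ be an ergodic round laminar measure of finite stretch.
\begin{itemize}
\item[(a)] If $\mu_m=\bar\mu$, then $E_{vol}(h)\lambda_h(m)\geq1+(n-2)s(m)$.
\item[(b)] If $\mu_m$ is carried by the frames tangent to a closed totally geodesic surface with group $G$, then $\delta_h(G)\lambda_h(m)\geq1$.
\end{itemize}
\end{thm}

We begin with two lemmas. Both are valid for $n=2$ as well.

\begin{lemm}\label{stretch}
Let $m$ be a round laminar measure with $s=s(m)<\infty$. Then
$$\int\cL(N(\theta)Q)\,dm(\theta)=s\,\cL(Q)$$
for every positively ordered $Q$. Moreover $s\geq1$, and $s=1$ only if $m$ is carried by $\Gamma\bs\cF$.
\end{lemm}
\begin{proof}
For $g\in H$ we have $N(\theta g)\in HN(\theta)g$. By invariance of $m$, we may therefore take $Q=(\infty,0,1,e^t)$. The integrand is then $D_t(\theta)$. Its integral is a nonnegative additive function of $t$, and so equals $st$.

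Now integrate \eqref{relation} for the quadruple $N(\theta)Q$. Jensen's inequality gives
$$1\geq e^{-s\cL(Q)}+e^{-s\cL(Q^\perp)},$$
which forces $s\geq1$. If $s=1$, then Jensen's inequality is an equality and $\cL(N(\theta)Q)=\cL(Q)$ almost surely. Applying this to all rational $Q$ shows that $N(\theta)$ is almost surely the identity.
\end{proof}

\begin{lemm}\label{smear}
If $m$ is a round laminar measure, then $\mu_m$ is $H$-invariant. If $m$ is ergodic, then so is $\mu_m$.
\end{lemm}
\begin{proof}
Let $\Lambda$ be the normal subgroup of index three in $\mathrm{PSL}(2,\Z)$. It acts simply transitively on the triangles of the Farey tessellation. For round $\theta$, the orbit $\hat\theta H$ depends only on $\theta H$ and carries a Haar measure. Its subset $\cT(\theta)=\hat\theta\cT$ consists of the frames based in the ideal triangle with vertices $\theta(0),\theta(1),\theta(\infty)$. Moving the vertices of the Farey tessellation by a homeomorphism of the circle produces another tessellation. Hence the sets $\cT(\theta\tau)$, $\tau\in\Lambda$, partition $\hat\theta H$ up to measure zero.

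Let $b\in H$ and let $\phi\geq0$ be a Borel function on $\Gamma\bs\cF$. Since $H$ is unimodular and $m$ is $\Lambda$-invariant,
\begin{align*}
\int_X\Big(\int_{\cT(\theta)b}\phi\Big)dm&=\sum_{\tau\in\Lambda}\int_X\Big(\int_{\cT(\theta)b\,\cap\,\cT(\theta\tau)}\phi\Big)dm\\
&=\sum_{\tau\in\Lambda}\int_X\Big(\int_{\cT(\theta\tau^{-1})b\,\cap\,\cT(\theta)}\phi\Big)dm=\int_X\Big(\int_{\cT(\theta)}\phi\Big)dm.
\end{align*}
This is the invariance of $\mu_m$. If $B\subset\Gamma\bs\cF$ is $H$-invariant, then the set of round $\theta$ with $\hat\theta\in B$ is $H$-invariant and has $m$-measure $\mu_m(B)$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{drift.thm}]
Write $s=s(m)$ and $\lambda=\lambda_h(m)$, and fix $\varepsilon>0$. Choose a compact set $\cK\subset\cH$ with $m\{N(\theta)\in\cK\}\geq9/10$. For $t\in\N$, let $W_t\subset X$ be the set of round $\theta$ such that
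$$N(\theta)\in\cK,\quad N(\theta a_t)\in\cK,\quad D^h_t(\theta)\leq(\lambda+\varepsilon)t,\quad D_t(\theta)\geq(s-\varepsilon)t.$$
Since $a_1$ acts ergodically, the theorems of Birkhoff and Kingman give $m(W_t)\geq1/2$ for large $t$. Below, $C$ denotes constants that do not depend on $t$, $\theta$ or $\gamma$.

\medskip
\noindent{\bf Claim 1:} {\em If $\kappa\in\mathrm{SO}(2)$ and $N(\theta\kappa)\in\cK$, then $d(p(\theta),p(\theta\kappa))\leq C$. If $g,g'\in H$ satisfy $N(\theta g),N(\theta g')\in\cK$ and $d(p(\theta g),p(\theta g'))\leq\mathrm{diam}\,\Delta$, then $d(gz_0,g'z_0)\leq C$.}
\medskip

The first distance is a continuous function of $(N(\theta\kappa),\kappa)$, which varies in a compact set. For the second statement write $\widehat{\theta g'}=\widehat{\theta g}\,b$, where $b\in H$ moves $z_0$ by at most $\mathrm{diam}\,\Delta$. Then $g^{-1}g'=N(\theta g)^{-1}\,b\,N(\theta g')$ lies in a fixed compact set of homeomorphisms. Such a set meets $H$ in a compact set, and the claim follows.

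Represent each point of $X$ by the unique $\theta$ with $p(\theta)\in\Delta$. For $\gamma\in\Gamma$ let
$$I(\theta,\gamma)=\{\kappa\in\mathrm{SO}(2):\theta\kappa\in W_t,\ p(\theta\kappa a_t)\in\gamma\Delta\}.$$
By Claim 1, the points $\kappa a_tz_0$ with $\kappa\in I(\theta,\gamma)$ form a set of diameter at most $C$ on a circle of radius $t$. So $I(\theta,\gamma)$ has measure at most $Ce^{-t}$. If it is nonempty, then $P(\theta)$ meets $\gamma\Delta$ and, again by Claim 1, $\gamma$ belongs to
$$\Gamma_t=\{\gamma\in\Gamma:d_h(o,\gamma o)\leq(\lambda+\varepsilon)t+C,\ d(o,\gamma o)\geq(s-\varepsilon)t-C\}.$$
Since $m$ is $\mathrm{SO}(2)$-invariant, we obtain
\begin{equation}\label{count}
\frac12\leq m(W_t)\leq Ce^{-t}\sum_{\gamma\in\Gamma_t}m\{\theta:P(\theta)\cap\gamma\Delta\neq\emptyset\}.
\end{equation}

\noindent{\bf Claim 2:} {\em If $\mu_m=\bar\mu$, then $m\{\theta:P(\theta)\cap\gamma\Delta\neq\emptyset\}\leq Ce^{-(n-2)d(o,\gamma o)}$.}
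\medskip

The $k\in\cT$ with $d(z_0,kz_0)\leq1$ form a set of positive measure. For such $k$, the frame $\hat\theta k$ is tangent to $P(\theta)$ and is based in the ball $B$ of radius $1+\mathrm{diam}\,\Delta$ about $o$. The law of $\hat\theta k$ is dominated by the $\Gamma$-invariant lift of $\mu_m$ to $\cF$. So it is enough to bound the Liouville measure of the frames based in $B$ whose plane meets $\gamma\Delta$. At each point of $B$, such a frame spans a plane making an angle at most $Ce^{-d(o,\gamma o)}$ with the direction of $\gamma o$. A random $2$-plane in $\R^n$ makes an angle at most $\alpha$ with a given vector with probability $O(\alpha^{n-2})$. This proves Claim 2.

In case (a), Claim 2 and \eqref{count} give
$$\#\{\gamma\in\Gamma:d_h(o,\gamma o)\leq(\lambda+\varepsilon)t+C\}\geq C^{-1}e^{t+(n-2)(s-\varepsilon)t}.$$
Let $t\to\infty$ and then $\varepsilon\to0$.

In case (b), let $P_0$ be the plane preserved by $G$. For almost every $\theta$, the plane $P(\theta)$ is one of the finitely many translates $\gamma_jP_0$ that meet $\Delta$. If $\gamma\Delta$ meets $\gamma_jP_0$, then $\gamma o$ is at bounded distance from $\gamma_jGo$. Hence \eqref{count} gives
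$$\#\{\gamma\in G:d_h(o,\gamma o)\leq(\lambda+\varepsilon)t+C\}\geq C^{-1}e^t,$$
and we conclude in the same way.
\end{proof}

\section{Limits of asymptotically geodesic surfaces}\label{limit.section}

Let $S_i$ be asymptotically geodesic, with homotopy classes $\Pi_i$ and with $F_i,f_i,q_i$ as in Lemma \ref{geodesic.lemm}. After passing to a subsequence, assume that
$$\frac{\area_h(\Pi_i)}{\area(S_i)}\to\cA\quad\text{and}\quad\nu_{S_i}\to\nu.$$
Choose an immersion $u_i:S_i\to M$, homotopic to the given one, with $h$-area at most $\area_h(\Pi_i)+\area(S_i)/i$. Write $u_i^*h=w_i^2\rho_i$, where $\rho_i$ is hyperbolic and $w_i>0$, and uniformize $(S_i,\rho_i)=F_i'\bs\H^2$.

The identity of $S_i$ induces an orientation preserving homeomorphism $\psi_i$ of $S^1$ that conjugates $F_i'$ to $F_i$. Lifting the homotopy, we get a lift $u_i:\H^2\to\H^n$ that is equivariant for the same isomorphism of $F_i'$ onto a subgroup of $\Gamma$ as
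$$\theta_i=q_i\circ\psi_i\in\cE.$$

From now on $g$ is a Haar random point of $F_i'\bs H$ and $\E$ is the corresponding average. We write $w_i(g)$ for $w_i(gz_0)$. Let $m_i$ be the law of $\Gamma\theta_ig$, which is a laminar measure. Set
\begin{equation}\label{ell}
\ell_i=\lim_{t\to\infty}\frac1t\,\E\,d_h(u_i(gz_0),u_i(ga_tz_0)).
\end{equation}
By subadditivity the limit is also the infimum over $t>0$. The path $t\mapsto u_i(ga_tz_0)$ has $h$-speed $w_i(ga_t)$, and $\area(S_i)/2\pi|\chi(S_i)|\to1$. Hence
\begin{equation}\label{cs}
\ell_i\leq\E w_i\leq(\E w_i^2)^{1/2}\longrightarrow\sqrt{\cA}.
\end{equation}

The structures $F_i$ and $F_i'$ need not stay a bounded Teichm\"uller distance apart. The next result shows that we can nevertheless take a limit.

\begin{thm}\label{limit.thm}
A subsequence of $m_i$ converges weakly to a round laminar measure $m$ of finite stretch. The measure $\mu_m$ projects to $\nu$, and along this subsequence $\lambda_h(m)\leq\liminf\ell_i$.
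\end{thm}
\begin{proof}
We apply the notation of Section \ref{laminar.section} also to the surface $F_i\bs\H^2$. The law of $F_i\psi_ig$ is a round laminar measure there. Call its stretch $s_i$.

\medskip
\noindent{\bf Claim 1:} {\em The $s_i$ are bounded, and $\int D_t^h\,dm_i\leq t\ell_i+C$ for all $t>0$ and all large $i$, with $C$ independent of $t$ and $i$.}
\medskip

Set $x_t=f_i(p(\psi_iga_t))$. As $t$ increases, $x_t$ moves monotonically along the image under $f_i$ of a geodesic. Thus \eqref{morse} and the invariance of Haar measure give, for $j\in\N$,
$$j\,\E\,d_h(x_0,x_t)\leq\E\,d_h(x_0,x_{jt})+jC_0.$$
The distance from $x_t$ to $u_i(ga_tz_0)$ is a continuous function of $ga_t\in F_i'\bs H$, so it is bounded by a constant depending only on $i$. Dividing by $j$ and letting $j\to\infty$, we get
$$\E\,d_h(x_0,x_t)\leq t\ell_i+C_0.$$
With $t=1$ this gives $s_i\leq2K(\ell_i+C_0)$. Finally $\widehat{\theta_ig}=\widehat{q_iy}$ for $y=\widehat{\psi_ig}$. So Lemma \ref{geodesic.lemm} (b) shows that $d(x_t,p(\theta_iga_t))\to0$ uniformly, and the claim follows.

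By Lemma \ref{smear}, applied to the surface, we have:
\begin{equation}\label{haar}
\text{if $k\in\cT$ is uniform and independent of $g$, then $\widehat{\psi_ig}\,k$ is Haar random in $F_i\bs H$.}
\end{equation}

\noindent{\bf Claim 2:} {\em For each $\varepsilon>0$ there is a compact set $\cK\subset\cH$ such that, for every $i$, $N(\psi_ig)\in\cK$ with probability at least $1-\varepsilon$.}
\medskip

Write $\psi=N(\psi_ig)$. Lemma \ref{stretch} gives $\E\,\cL(\psi Q)=s_i\cL(Q)$. We need a similar bound for $\psi^{-1}$.

Let $L_i$ and $L_i'$ be the Liouville currents on $S_i$ of the structures $F_i$ and $F_i'$. Then $s_i$ is the length of $L_i'$ for $F_i$ divided by its length for $F_i'$. By Bonahon \cite{bonahon}, the length of a current for a hyperbolic structure is its intersection number with the Liouville current of that structure. The intersection number $\iota$ is symmetric, and $\iota(L_i,L_i)=\iota(L_i',L_i')=\pi^2|\chi(S_i)|$. Therefore
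$$s_i=\frac{\iota(L_i,L_i')}{\pi^2|\chi(S_i)|}$$
is unchanged when the two structures are exchanged. In other words, the law of $F_i'\psi_i^{-1}y$, with $y$ Haar random in $F_i\bs H$, also has stretch $s_i$.

We have $\psi^{-1}k=g^{-1}\psi_i^{-1}(\widehat{\psi_ig}\,k)$. Hence \eqref{haar} and Lemma \ref{stretch} give
$$\E\int_{\cT}\cL(\psi^{-1}kQ')\,dk=s_i\cL(Q')$$
for every $Q'$. Given $Q$, choose $Q'$ whose two arcs contain those of $Q$ in their interiors. The same is then true of $kQ'$ for $k$ in a neighborhood of the identity, and this neighborhood meets $\cT$ in positive measure. By monotonicity of $\cL$ we get $\E\,\cL(\psi^{-1}Q)\leq C(Q)s_i$. The claim now follows from Claim 1, Markov's inequality and Lemma \ref{compact.homeo}.

We can now extract the limit. By Lemma \ref{geodesic.lemm} (a), the sets
$$\cQ_j=(\Gamma\bs\cF)\cup\{\Gamma q_iy:i\geq j,\ y\in H\}$$
are compact and decrease to $\Gamma\bs\cF$. Since $\theta_ig=(q_i\widehat{\psi_ig})\circ N(\psi_ig)$, Claim 2 gives $m_i(\cQ_j\cK)\geq1-\varepsilon$ for $i\geq j$. By Prokhorov's theorem a subsequence converges to a laminar measure $m$. The compact sets $\cQ_j\cK$ have $m$-measure at least $1-\varepsilon$, and their intersection $(\Gamma\bs\cF)\cK$ consists of round circles. So $m$ is round.

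The function $D_t^h$ is continuous and nonnegative. Claim 1 therefore gives $\int D_t^h\,dm\leq t\liminf\ell_i+C$. Hence $s(m)<\infty$ and $\lambda_h(m)\leq\liminf\ell_i$.

Finally, let $\phi\in C^0(Gr_2(M))$, viewed as a function of frames. The function $\theta\mapsto\int_\cT\phi(\hat\theta k)\,dk$ is bounded and continuous, so $\mu_{m_i}(\phi)\to\mu_m(\phi)$. Let $\phi_i(z)$ be the value of $\phi$ on the tangent plane of $f_i$ at $z$. Lemma \ref{geodesic.lemm}, dominated convergence in $k$, and \eqref{haar} give
$$\mu_{m_i}(\phi)=\E\int_\cT\phi_i(\widehat{\psi_ig}\,kz_0)\,dk+o(1)=\nu_{S_i}(\phi)+o(1).$$
Thus $\mu_m$ projects to $\nu$.
\end{proof}

\section{Asymptotic inequality}

We keep the notation of Section \ref{limit.section} and pass to the subsequence given by Theorem \ref{limit.thm}.

\begin{thm}\label{ineq.thm}
\begin{itemize}
\item[(a)] If $\nu=\bar\nu$, then $E_{vol}(h)\sqrt{\cA}\geq n-1$. If moreover $E_{vol}(h)=n-1$ and $\cA=1$, then $m$ is the measure $\bar\mu$ on $\Gamma\bs\cF$, and
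\begin{equation}\label{equality}
\ell_i\to1,\qquad\E(w_i-1)^2\to0.
\end{equation}
\item[(b)] If $n=3$, then $\max\{E_{vol}(h)/2,\delta_F(h)\}\sqrt{\cA}\geq1$. If moreover $M$ has no closed totally geodesic surface, then $\nu=\bar\nu$.
\end{itemize}
\end{thm}
\begin{proof}
Let $m=\int m_\omega\,d\omega$ be the ergodic decomposition. Almost every $m_\omega$ is round and has finite stretch. The quantities $s(m)$, $\mu_m$ and $\lambda_h(m)$ are the averages of the corresponding quantities for $m_\omega$. For the drift this follows from dominated convergence, because $t^{-1}\int D^h_t\,dm_\omega\leq Ks(m_\omega)$.

Suppose $\nu=\bar\nu$. The measure $\mu_m$ is $\mathrm{SO}(2)$-invariant and projects to $\bar\nu$, so $\mu_m\leq2\bar\mu$. Since $\bar\mu$ is ergodic, $\mu_m=\bar\mu$ and $\mu_{m_\omega}=\bar\mu$ for almost every $\omega$. Now \eqref{cs}, Theorem \ref{limit.thm}, Theorem \ref{drift.thm} (a) and Lemma \ref{stretch} give
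$$\sqrt{\cA}\geq\limsup\E w_i\geq\liminf\ell_i\geq\lambda_h(m)\geq\frac{1+(n-2)s(m)}{E_{vol}(h)}\geq\frac{n-1}{E_{vol}(h)}.$$
If both ends equal $1$, then $\ell_i$, $\E w_i$ and $\E w_i^2$ all tend to $1$, which gives \eqref{equality}. Also $s(m)=1$, because $n\geq3$. By Lemma \ref{stretch}, $m$ is carried by $\Gamma\bs\cF$, and then $m=\mu_m=\bar\mu$ by invariance. This proves (a).

Suppose $n=3$. By Lemma \ref{smear} and Theorem \ref{ratner}, almost every $m_\omega$ falls under one of the two cases of Theorem \ref{drift.thm}. So $\max\{E_{vol}(h)/2,\delta_F(h)\}\lambda_h(m_\omega)\geq1$, and we integrate in $\omega$. If there is no closed totally geodesic surface, then only the first case occurs and $\mu_m=\bar\mu$.
\end{proof}

\section{Totally geodesic planes and rigidity}

We continue with the same notation and treat the case of equality.

\begin{thm}\label{rigid.thm}
If $\nu=\bar\nu$, $E_{vol}(h)=n-1$ and $\cA=1$, then $h$ has constant sectional curvature $-1$.
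\end{thm}

We assume these hypotheses throughout the section. For $R>0$, let $\cI_R$ be the space of pairs $(\theta,u)$, where $\theta\in\cF$ and $u:\H^2\to(\H^n,d_h)$ is a distance preserving map with
$$d(u(z),\theta(z))\leq4R\quad\text{for all }z\in\H^2.$$
We give it the topology of locally uniform convergence. Then $\Gamma\bs\cI_R$ is compact, and $H$ acts continuously on it.

\begin{prop}\label{planes}
For some $R$ there is a closed $\Gamma\times H$-invariant set $Y\subset\cI_R$ that projects onto $\cF$ and such that the flow $a_t$ on $\Gamma\bs Y$ is topologically mixing.
\end{prop}
\begin{proof}
Consider the path $c(t)=u_i(ga_tz_0)$.

\medskip
\noindent{\bf Claim 1:} {\em For $z,z'\in\H^2$, $d_h(u_i(gz),u_i(gz'))\to d(z,z')$ in probability.}
\medskip

By invariance we may take $z=z_0$ and $z'=a_tz_0$. The $h$-length of $c|_{[0,t]}$ tends to $t$ in $L^1$, by \eqref{equality}. Its excess over $d_h(c(0),c(t))$ is nonnegative. Since \eqref{ell} is an infimum, this excess has mean at most $t(\E w_i-\ell_i)$, which tends to zero.

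\medskip
\noindent{\bf Claim 2:} {\em There is $R=R(K)$ such that, with probability tending to one, $u_i(gz_0)$ is within distance $R$ of the hyperbolic geodesic $\sigma_g$ with endpoints $\theta_ig(0)$ and $\theta_ig(\infty)$.}
\medskip

Choose $R_1$ with $\cosh R_1\geq4K^2$ and set $R=(1+4K^2)R_1$. Consider an arc of $h$-length $l$ that stays at distance at least $R_1$ from $\sigma_g$ and has both endpoints within distance $r$ of $\sigma_g$. Projection to $\sigma_g$ divides its hyperbolic length by at least $\cosh R_1$. So its endpoints are at $h$-distance at most $2Kr+l/4$. If $r=R_1$ and the arc reaches distance $R$, then $l\geq8KR_1$ and this bound is at most $l/2$.

The path $c$ stays within a distance of $\sigma_g$ that depends only on $i$. Apply the above to the maximal subarcs of $c|_{[0,t]}$ outside the $R_1$-neighborhood of $\sigma_g$ that reach distance $R$. At most two of them contain an endpoint of $[0,t]$. Let $\chi(g)$ be the indicator of the event $d(u_i(gz_0),\sigma_g)>R$. Since $\sigma_{ga_\tau}=\sigma_g$, we obtain
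$$d_h(c(0),c(t))\leq\int_0^tw_i(ga_\tau)\Big(1-\frac12\chi(ga_\tau)\Big)d\tau+C_i,$$
with $C_i$ independent of $g$ and $t$. Averaging, dividing by $t$ and letting $t\to\infty$ gives $\E(w_i\chi)\leq2(\E w_i-\ell_i)$. By \eqref{equality}, $\E\chi\to0$.

\medskip
\noindent{\bf Claim 3:} {\em For $z\in\H^2$, we have $d(u_i(gz),\widehat{\theta_ig}(z))\leq4R$ with probability tending to one.}
\medskip

Choose $b,b'\in H$ that send the geodesic $(0,\infty)$ to two perpendicular geodesics and send $z_0$ to their common point $z$. For $\theta\in\cE$, let $U(\theta)$ be the intersection of the closed $R$-neighborhoods of the geodesics with endpoints $\theta b(0),\theta b(\infty)$ and $\theta b'(0),\theta b'(\infty)$. This is a convex set.

If $\theta\in\cF$, these geodesics meet perpendicularly at $\theta(z)$, so $U(\theta)\subset\overline B_{3R}(\theta(z))$. Hence, for $\theta$ in a neighborhood of $\Gamma\bs\cF$ in $X$, the set $U(\theta)$ contains $\hat\theta(z)$ and misses the sphere of radius $4R$ about it. By convexity it lies inside that sphere. The $m_i$-measure of this neighborhood tends to one, since $m_i\to\bar\mu$. Claim 2, applied to $gb$ and $gb'$, gives $u_i(gz)\in U(\theta_ig)$ with probability tending to one. This proves Claim 3.

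Let $H_0$ be a countable dense subgroup of $H$ and let $Z=H_0z_0$. Consider the laws of $(\theta_ig,(u_ig)|_Z)$ on $\Gamma\bs(\cE\times(\H^n)^Z)$, with the product topology. They are $H_0$-invariant, and they are tight by Theorem \ref{limit.thm} and Claim 3. By Claims 1 and 3, a subsequential limit is carried by restrictions to $Z$ of elements of $\cI_R$. Restriction embeds the compact space $\Gamma\bs\cI_R$. We thus obtain an $H_0$-invariant probability measure on $\Gamma\bs\cI_R$ that projects to $\bar\mu$. It is $H$-invariant by continuity.

Since $\bar\mu$ is ergodic, some ergodic component of this measure also projects to $\bar\mu$. Let $\Gamma\bs Y$ be its support. It projects onto $\Gamma\bs\cF$ by compactness, and it is topologically mixing by the Howe--Moore theorem.
\end{proof}

A distance preserving map $u$ sends geodesics to geodesics and preserves the angles between them. So it is a smooth totally geodesic isometric embedding. It is determined, through the exponential map of $h$, by its frame $j(u)$ at $z_0$. This frame belongs to the bundle $V_h$ of $h$-orthonormal $2$-frames over $\H^n$, and it spans a plane of sectional curvature $-1$. Also $u$ determines $\theta$, since two elements of $\cF$ at bounded distance coincide. Hence $j:Y\to V_h$ is continuous and injective.

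We now switch to the hyperboloid model. Elements of $\cF$ become linear isometric embeddings $\R^{2,1}\to\R^{n,1}$, and $\langle\cdot,\cdot\rangle$ denotes the Lorentz product. Let $\xi_\pm\in\R^{2,1}$ be the null vectors with
$$a_t\xi_\pm=e^{\pm t}\xi_\pm,\qquad z_0=\tfrac12(\xi_++\xi_-),\qquad\langle\xi_-,\xi_+\rangle=-2.$$

\begin{lemm}\label{closing}
For all $(\theta,u)$ and $(\theta',u')$ in $Y$,
$$-\tfrac12\langle\theta\xi_-,\theta'\xi_+\rangle\leq\exp d_h(u(z_0),u'(z_0)).$$
\end{lemm}
\begin{proof}
Any two points of $\H^n$ lie in a common plane, and $Y$ projects onto $\cF$. So $|d_h-d|\leq8KR$. The hyperbolic translation length $|\gamma|$ of $\gamma\in\Gamma$ therefore satisfies, for every $x$,
$$|\gamma|=\lim_{k\to\infty}\frac1kd_h(x,\gamma^kx)\leq d_h(x,\gamma x).$$

By topological mixing there are $y_l=(\theta_l,u_l)\in Y$, $t_l\to\infty$ and $\gamma_l\in\Gamma$ such that $y_l\to(\theta',u')$ and $\gamma_l^{-1}y_la_{t_l}\to(\theta,u)$. Joining $u(z_0)$ to $\gamma_lu(z_0)$ by way of $u_l(z_0)$ and $u_l(a_{t_l}z_0)$, we find
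\begin{equation}\label{translation}
|\gamma_l|\leq d_h(u(z_0),u'(z_0))+t_l+o(1).
\end{equation}

Regard $\R^{2,1}$ as a subspace of $\R^{n,1}$, and extend $a_t$ by the identity on its orthogonal complement. Extend $\theta_l$ to $k_l\in O(n,1)$. Then $\tilde k_l=\gamma_l^{-1}k_la_{t_l}$ extends $\gamma_l^{-1}\theta_la_{t_l}$. Along a subsequence, $k_l$ and $\tilde k_l$ converge to extensions of $\theta'$ and $\theta$, respectively. As $t\to\infty$, the map $e^{-t}a_t$ converges to $v\mapsto-\frac12\langle v,\xi_-\rangle\xi_+$. Since $\gamma_l=k_la_{t_l}\tilde k_l^{-1}$, it follows that
$$e^{-t_l}\,\mathrm{tr}\,\gamma_l\to-\tfrac12\langle\theta\xi_-,\theta'\xi_+\rangle.$$
All eigenvalues of $\gamma_l$ other than $e^{|\gamma_l|}$ have modulus at most one. So $\mathrm{tr}\,\gamma_l\leq e^{|\gamma_l|}+n$, and \eqref{translation} gives the lemma.
\end{proof}

\begin{prop}\label{lipschitz}
On each compact subset of $Y$, the embedding $\theta$ is a Lipschitz function of the frame $j(u)$. Consequently $j(Y)$ has positive Lebesgue measure in $V_h$.
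\end{prop}
\begin{proof}
Take $(\theta,u)$ and $(\theta',u')$ in a compact subset of $Y$. Let $\delta$ be the distance between $j(u)$ and $j(u')$, which we may assume small, and set $W=\theta'-\theta$. Since $j$ is a homeomorphism from this compact set onto its image, the norm $|W|$ tends to zero uniformly with $\delta$.

Let $b$ vary in a compact subset of $H$, and set
$$\xi=b\xi_-,\quad\eta=b\xi_+,\quad x_\pm=u(ba_{\pm1}z_0),\quad x_\pm'=u'(ba_{\pm1}z_0).$$
Then $d_h(x_\pm,x_\pm')\leq C\delta$. Let $\Phi=\exp(d_h-2)$. Apply Lemma \ref{closing} to $(\theta,u)ba_{-1}$ and $(\theta',u')ba_1$, and then again with the two pairs exchanged. Using $\langle\xi,\eta\rangle=-2$, we get
\begin{equation}\label{exchange}
1-\tfrac12\langle\theta\xi,W\eta\rangle\leq\Phi(x_-,x_+'),\qquad1-\tfrac12\langle W\xi,\theta\eta\rangle\leq\Phi(x_-',x_+).
\end{equation}

The geodesic from $x_-$ to $x_+$ minimizes beyond both endpoints, so these are not cut points of each other. By compactness, $\Phi$ is smooth with uniform bounds near all such pairs. Also $\Phi(x_-,x_+)=\Phi(x_-',x_+')=1$. Hence each right-hand side in \eqref{exchange} is $1+O(\delta)$. Their sum minus $2$ is a mixed second difference of $\Phi$, so the sum is $2+O(\delta^2)$.

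Since $\theta$ and $\theta'$ are both isometric,
$$\langle\theta\xi,W\eta\rangle+\langle W\xi,\theta\eta\rangle+\langle W\xi,W\eta\rangle=0.$$
Combining this identity with \eqref{exchange} gives
\begin{equation}\label{two.bounds}
|\langle\theta\xi,W\eta\rangle|\leq C(\delta+|W|^2),\qquad\langle W\xi,W\eta\rangle\leq C\delta^2.
\end{equation}

Every pair of future null vectors with product $-2$ has the form $(b\xi_-,b\xi_+)$. Let $\zeta(\alpha)=(1,\cos\alpha,\sin\alpha)$. By homogeneity, \eqref{two.bounds} holds with a uniform $C$ for $\xi=\zeta(\alpha)$ and $\eta=\zeta(\beta)$ whenever the angles $\alpha,\beta$ are at least $1/2$ apart.

Write $W=\theta W_1+W_2$, where $W_2$ takes values in the orthogonal complement of the image of $\theta$. The Lorentz product is positive definite on that complement. Any three distinct vectors $\zeta(\alpha)$ form a basis. Splitting the six multiples of $\pi/3$ into two triples, we see from the first bound in \eqref{two.bounds} that $|W_1|\leq C(\delta+|W|^2)$. The second bound then gives
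$$\langle W_2\zeta(\alpha),W_2\zeta(\alpha+1/2)\rangle\leq C(\delta+|W|^2)^2\quad\text{for all }\alpha.$$
Let $B$ be the maximum over $\alpha$ of the Lorentz norm of $W_2\zeta(\alpha)$. Since $\zeta'(\alpha)=\frac12(\zeta(\alpha+\pi/2)-\zeta(\alpha-\pi/2))$, the curve $W_2\zeta$ has speed at most $B$. At a maximizing $\alpha$, the left-hand side above is therefore at least $B^2/2$. We conclude that $|W|\leq C(\delta+|W|^2)$, and so $|W|\leq C\delta$ for small $\delta$.

Finally, $Y$ is a countable union of compact sets and projects onto $\cF$. The manifolds $V_h$ and $\cF$ have the same dimension, so Lipschitz maps between their subsets send null sets to null sets. Hence $j(Y)$ is not null.
\end{proof}

Let $\cZ\subset M$ be the closed set of points at which all sectional curvatures of $h$ equal $-1$.

\begin{lemm}\label{density}
Suppose that, for some $x\in M$, the set $V$ of $h$-unit vectors $v\in T_xM$ such that $\exp^h_x(rv)\in\cZ$ for all $r\geq0$ has positive measure. Then $\cZ=M$.
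\end{lemm}
\begin{proof}
Identify $T_o\H^n$ isometrically with $(T_xM,h)$. Use polar coordinates $(r,w)$ about $o$, and define $f:\H^n\to M$ by $f(r,w)=\exp^h_x(rw)$. The curvature tensor of $h$ is Lipschitz. So normal Jacobi fields, written in a parallel frame, solve $J''=J+\mathsf QJ$ with $|\mathsf Q|\leq C_1d_h(\cdot,\cZ)$. Fix $\varepsilon>0$ with $e^{C_1\varepsilon}<3/2$.

\medskip
\noindent{\bf Claim:} {\em If $v\in V$ and $t>0$, then $df$ multiplies lengths by factors in $[1/2,3/2]$ on the cone $\{(r,w):r\leq t,\ \angle(w,v)\leq\varepsilon e^{-t}\}$.}
\medskip

Suppose that $|df|\leq2$ on the part of the cone where $r\leq r_1$. On that part $d_h(f(r,w),f(r,v))\leq\varepsilon e^{r-t}$, so $\int_0^{r_1}|\mathsf Q|\leq C_1\varepsilon$ along each ray. A Jacobi field with $J(0)=0$ satisfies
$$J(r)=\sinh r\,J'(0)+\int_0^r\sinh(r-\tau)\,\mathsf Q(\tau)J(\tau)\,d\tau.$$
Since $\sinh(r-\tau)\sinh\tau\leq\sinh r$, Gronwall's inequality gives
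$$\Big|\frac{J(r)}{\sinh r}-J'(0)\Big|\leq(e^{C_1\varepsilon}-1)|J'(0)|\leq\frac12|J'(0)|\quad\text{for }r\leq r_1.$$
With the Gauss Lemma, this gives the claimed bounds for $r\leq r_1$. The claim follows by continuity in $r_1$.

Let $v_0$ be a density point of $V$ and let $r_0>2\,\mathrm{diam}(M,h)$. Let $B_t\subset\H^n$ be the ball of radius $r_0$ about $(t-r_0,v_0)$. For large $t$, its points $(r,w)$ satisfy $r\leq t$ and $\angle(w,v_0)\leq Ce^{-t}$. Since $v_0$ is a density point, each such $w$ is within $\varepsilon_te^{-t}$ of $V$, where $\varepsilon_t\to0$.

By the claim, for large $t$ the set $f(B_t)$ lies within $\varepsilon_t$ of $\cZ$, and $df$ multiplies lengths by at least $1/2$ on $B_t$. The latter implies that every path of length at most $\mathrm{diam}(M,h)$ starting at $f(t-r_0,v_0)$ lifts to $B_t$. So $f(B_t)=M$. Thus the closed set $\cZ$ is dense.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid.thm}]
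Over a point outside $\cZ$, the frames that span a plane of curvature $-1$ form a proper real analytic subset of the connected fiber of $V_h$, and hence a null set. So almost every frame in $j(Y)$ is based over $\cZ$.

The set $j(Y)$ is invariant under the frame flow of $h$, which corresponds to $a_t$ and preserves null sets. Therefore, for almost every frame in $j(Y)$, the geodesic tangent to its first vector projects into $\cZ$ at all rational times, and hence at all times. By Proposition \ref{lipschitz} and Fubini's theorem, the hypothesis of Lemma \ref{density} holds. Thus $\cZ=M$.
\end{proof}

\section{Proof of Theorems \ref{main.thm} and \ref{area.thm}}

\begin{proof}[Proof of Theorem \ref{area.thm}]
Pass to a subsequence that realizes the lower limit. The inequality is Theorem \ref{ineq.thm} (a). If equality holds, scale $h$ so that $E_{vol}(h)=n-1$ and apply Theorem \ref{rigid.thm}.

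Conversely, suppose $h$ has constant curvature, which is necessarily negative. By Mostow rigidity $h=c^2\varphi^*\bar h$ for some $c>0$ and some diffeomorphism $\varphi$ homotopic to the identity. Then $E_{vol}(h)=(n-1)/c$ and $\area_h(\Pi_i)\leq c^2\area(S_i)$, so equality holds.
\end{proof}

From now on $n=3$. The strict inequality in Theorem \ref{main.thm} (ii) comes from the next lemma, a standard consequence of the porosity of circles in the sphere.

\begin{lemm}\label{gap}
Every metric $h$ satisfies $\delta_F(h)<E_{vol}(h)$.
\end{lemm}
\begin{proof}
Write $\delta=E_{vol}(h)$. Coornaert \cite{coornaert} constructed a probability measure $\omega$ on $S^2_\infty$ with the following property: for each large $r$, the $d_h$-shadow from $o$ of the ball of radius $r$ about any point $y$ has measure comparable to $e^{-\delta d_h(o,y)}$. Give $S^2_\infty$ the round metric seen from $o$. Let $\xi_t$ be the point at distance $t$ on the hyperbolic ray from $o$ to $\xi$. By the Morse Lemma,
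\begin{equation}\label{shadow}
\omega(B(\xi,e^{-t}))\asymp e^{-\delta d_h(o,\xi_t)}\quad\text{for }t\geq0.
\end{equation}
In particular $\omega$ is doubling.

Let $G$ be a Fuchsian surface group, and let $U_r$ be the $r$-neighborhood of its limit circle. For small $r$, the balls of radius $2r$ about a maximal $r$-separated subset of the circle cover $U_r$. Each contains a ball of radius $r/4$ lying in $U_r\setminus U_{r/4}$, and these smaller balls have bounded overlap. By doubling, $\omega(U_r)\leq C\omega(U_r\setminus U_{r/4})$ with $C$ independent of $G$. Iterating, we get $\omega(U_r)\leq C_Gr^\alpha$, where $\alpha>0$ is independent of $G$.

Consider the $\gamma\in G$ with $k\leq d(o,\gamma o)<k+1$, where $k\geq1$. The balls of radius $e^{-k}$ about the directions of the points $\gamma o$ have bounded overlap, and they lie in $U_{C_Ge^{-k}}$. By \eqref{shadow}, the sum of $e^{-\delta d_h(o,\gamma o)}$ over these $\gamma$ is at most $C_G'e^{-\alpha k}$. Since $d_h\leq Kd$, it follows that $\delta_h(G)\leq\delta-\alpha/K$.
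\end{proof}

\begin{proof}[Proof of Theorem \ref{main.thm}]
We use three known facts.
\begin{itemize}
\item[(1)] For $\Pi\in S_\varepsilon(M)$, the quantity $\sup_{S_\Pi}|A|$ tends to zero with $\varepsilon$, uniformly in $\Pi$ (Seppi \cite{seppi}; see \cite[Proposition 4.1]{CMN}). By Gauss--Bonnet, a class of genus $g$ has $\area(\Pi)=(1+o_\varepsilon(1))4\pi(g-1)$.
\item[(2)] For large $g$, there are at most $(cg)^{2g}$ conjugacy classes of surface subgroups of genus at most $g$, where $c=c(M)$ (Kahn--Markovic \cite{KM}).
\item[(3)] We have $E(\bar h)=E_{\bar\nu}(\bar h)=2$. If $h$ is negatively curved and $\Pi$ is Fuchsian, then $E(h)\geq2\,\area(\Pi)/\area_h(\Pi)$ (\cite{CMN} and \cite[Section 2]{MN}).
\end{itemize}

Let $\mathcal S_\varepsilon$ be the family counted in the definition of either $E$ or $E_{\bar\nu}$, and set
$$\cA_\varepsilon=\inf_{\Pi\in\mathcal S_\varepsilon}\frac{\area_h(\Pi)}{\area(\Pi)},\qquad\cA=\lim_{\varepsilon\to0}\cA_\varepsilon.$$
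By (1), a class in $\mathcal S_\varepsilon$ with $\area_h(\Pi)\leq4\pi(L-1)$ has genus at most $1+(1+o_\varepsilon(1))L/\cA_\varepsilon$. By (2), the corresponding entropy is at most $2/\cA$. (This is the argument of \cite[Proposition 2.1]{MN}.) Choose $\Pi_i\in\mathcal S_{1/i}$ whose area ratios tend to $\cA$. The surfaces $S_i=S_{\Pi_i}$ are asymptotically geodesic by (1).

In the case of $E_{\bar\nu}$, these surfaces are equidistributed. Theorem \ref{area.thm} gives
$$E_{\bar\nu}(h)\leq\frac2{\cA}\leq\frac12E_{vol}(h)^2,$$
and equality forces $h$ to have constant curvature. Conversely, if $h$ has curvature $-c^{-2}$, then Mostow rigidity, (3) and scaling give $E(h)=E_{\bar\nu}(h)=2/c^2=E_{vol}(h)^2/2$. This proves (i).

In the case of $E$, Theorem \ref{ineq.thm} (b) gives the first inequality in (ii), and Lemma \ref{gap} gives the second. For $h=\bar h$ we have $E=2$, $E_{vol}=2$ and $\delta_F\leq1$, so the first inequality is an equality.

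If $M$ has no closed totally geodesic surface, then Theorem \ref{ineq.thm} (b) shows that the $S_i$ are equidistributed in the case of $E$ as well. So the proof of (i) applies to $E(h)$.

Suppose finally that $M$ has a closed totally geodesic surface $S$, with class $\Pi$. As in \cite[Proposition 5.2]{MN}, we perturb $\bar h$. Choose a smooth function $\phi$ with $\int_M\phi=0$ and $\int_S\phi<0$, and set $h_t=e^{2t\phi}\bar h$. For small $t$, the volume entropy of $h_t$ is the topological entropy of its geodesic flow \cite{manning}. By Katok--Knieper--Weiss \cite{KKW}, this entropy is differentiable at $t=0$, with derivative $-2$ times the mean of $\phi$. Hence $E_{vol}(h_t)=2+o(t)$. On the other hand $\area(\Pi)=\area(S)$, so (3) gives, for some $c>0$ and all small $t>0$,
$$E(h_t)\geq\frac{2\,\area(S)}{\area_{h_t}(S)}\geq2+ct>\frac12E_{vol}(h_t)^2.$$
This completes the proof of (iii).
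\end{proof}

\end{document}
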